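\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.9cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}{Example}

\DeclareMathOperator{\Gr}{\mathbf{Gr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}

\title{\bfseries Finiteness of totally geodesic submanifolds of higher codimension in negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

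\begin{document}
\maketitle

\begin{abstract}
We prove that a closed real-analytic $d$-manifold of negative curvature with infinitely many maximal closed totally geodesic submanifolds of dimension $k$ is an arithmetic locally symmetric space, provided that $k>2\log_2(d-k)+3$. If the curvature is strictly quarter-pinched, the same holds for every $k\ge2$. For analytic metrics, this proves a conjecture of Filip, Fisher and Lowe in all but the lowest $O(\log d)$ dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $M$ be a closed connected Riemannian $d$-manifold of negative sectional curvature. Our standing assumption is that the metric is real-analytic. A \emph{geodesic $k$-submanifold} will be a closed, connected, immersed totally geodesic submanifold of dimension $k\ge2$; two of them are identified if they have the same image. It is \emph{maximal} if $k<d$ and it lies in no geodesic submanifold of dimension strictly between $k$ and $d$. We ask which manifolds can contain infinitely many maximal geodesic submanifolds.

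\paragraph{Geodesic submanifolds and local symmetry.}
A generic metric has no totally geodesic submanifolds other than geodesics and open sets \cite{MW}, whereas many arithmetic manifolds have infinitely many maximal ones. Among real and complex hyperbolic manifolds, only the arithmetic ones can have infinitely many, by the theorems of Bader, Fisher, Miller and Stover \cite{BFMS1,BFMS2}; see also \cite{MM,BU}.

Filip, Fisher and Lowe conjectured that a closed negatively curved manifold with infinitely many maximal geodesic submanifolds is locally symmetric \cite[Conjecture~4.2.1]{FFL}. They proved this for hypersurfaces when the metric is analytic. To our knowledge, the conjecture has not been established in any higher codimension. Our main theorem does so in a range where the codimension may be exponentially larger than the dimension.

\begin{Thm}\label{thm: main}
Let $M$ be a closed real-analytic $d$-manifold of negative curvature containing infinitely many maximal geodesic $k$-submanifolds. Suppose that one of the following holds:
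\begin{enumerate}[label=\normalfont(\arabic*),itemsep=0mm]
\item $k>2\log_2(d-k)+3$;
\item $2k\ge d$, and $(d,k)$ is none of $(4,2)$, $(8,4)$, $(16,8)$.
\end{enumerate}
Then $M$ is locally symmetric and arithmetic.
\end{Thm}

\begin{Rmk}[On the range of dimensions]\label{rmk: range}
Write $p=2^{4i+j}p'$ with $p'$ odd and $0\le j\le3$, and let $\rho(p)=8i+2^j$ be the Radon--Hurwitz number. The proof allows us to weaken (1) to the condition that $k>\rho(p)+1$ for all $1\le p\le d-k$. Thus all $k\ge14$ are covered when $d=100$, and all $k\ge20$ when $d=1000$.
\end{Rmk}

Under a pinching hypothesis, no restriction on the dimensions is needed.

\begin{Thm}\label{thm: pinched}
Let $M$ be a closed real-analytic manifold with sectional curvatures in $(-4,-1]$. If $M$ contains infinitely many maximal geodesic submanifolds, then $M$ has constant curvature and is arithmetic.
\end{Thm}

For instance, every strictly quarter-pinched analytic metric on a Gromov--Thurston manifold \cite{GT} has only finitely many maximal geodesic submanifolds.

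Torkaman and Zhang \cite{TZ} proved that the intersection points of two sequences of maximal geodesic submanifolds of complementary dimensions equidistribute in an arithmetic hyperbolic manifold. They observed that the conjecture above decides whether this question arises in variable curvature at all. One of two complementary dimensions is at least $d/2$, so Theorem~\ref{thm: main} gives the following answer.

\begin{Cor}
Let $M$ be a closed real-analytic $d$-manifold of negative curvature, and let $2\le k\le d-2$. Suppose that $M$ contains infinitely many maximal geodesic submanifolds of each of the dimensions $k$ and $d-k$. Unless $d=2k\in\{4,8,16\}$, the manifold $M$ is locally symmetric and arithmetic.
\end{Cor}

\paragraph{Generalization.}
Both theorems come from one statement, which involves neither maximality nor any hypothesis on $d$, $k$ or the pinching. Infinitesimal totally geodesic deformations of the universal cover of a geodesic submanifold $S$ are normal vector fields, which we call \emph{Jacobi sections}. We say that $S$ has \emph{Clifford type} if some nonzero space of Jacobi sections, invariant under a finite index subgroup of $\pi_1(S)$, contains no nonzero section that vanishes along a complete geodesic. Precise definitions are in \S\ref{sec: jacobi}.

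\begin{Thm}\label{thm: general}
Let $M$ be a closed real-analytic manifold of negative curvature, and let $k\ge2$. There is a finite collection of locally symmetric geodesic submanifolds of dimension greater than $k$, possibly including $M$ itself, with the following property. Apart from finitely many exceptions, each geodesic $k$-submanifold has Clifford type or is contained in a member of the collection.
\end{Thm}

In \S\ref{sec: clifford} we show that Clifford type cannot occur under the numerical hypotheses of Theorem~\ref{thm: main} or the pinching hypothesis of Theorem~\ref{thm: pinched}. Under these hypotheses, therefore, all but finitely many geodesic $k$-submanifolds, maximal or not, are themselves locally symmetric.

\paragraph{The method.}
By analyticity, infinitely many geodesic submanifolds must belong to a continuous family of complete totally geodesic submanifolds. This observation is the starting point of \cite{FFL}. A family of hypersurfaces sweeps out an open set, and \cite{FFL} proceeds from there using the dynamics of the geodesic and frame flows. In higher codimension, the set swept out may be a proper submanifold, with no evident reason to be totally geodesic.

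We study instead the tangent space to the family at a closed member $S$. It is a space of Jacobi sections on which $\pi_1(S)$ acts. The Wronskian of two Jacobi sections is a Killing field, and this forces $S$ to be locally symmetric. We then show that on irreducible subspaces, the action of $\pi_1(S)$ extends to the Lie algebra of Killing fields, up to a compact factor. With this extension the Jacobi equation can be solved explicitly. The solution shows that the family sweeps out a totally geodesic, locally symmetric submanifold.

\paragraph{Discussion on related works.}
Several ingredients have earlier counterparts. For scalar equations $\nabla^2 w=wq$, the Killing fields $v\nabla w-w\nabla v$ are a basic tool of He, Petersen and Wylie \cite{HPW}. Ferus \cite{Ferus} used Radon--Hurwitz numbers to bound the dimension of totally geodesic foliations in positive curvature, and Proposition~\ref{prop: clifford}(1) is in the same spirit. Deriving finiteness from the monodromy of special subvarieties is a strategy familiar from \cite{EFW} and \cite{BU}. In other directions, the hypersurface theorem has been extended to magnetic flows \cite{MRT}, a related question for products is studied in \cite{Hanson}, and \cite{Zhang} gives a non-algebraic Anosov flow with infinitely many invariant submanifolds.

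Our results fall short of the full conjecture in two respects.
\begin{itemize}[itemsep=0mm,topsep=1mm]
\item We make no claim about submanifolds of Clifford type. They do exist in small dimensions; see Example~\ref{eg: lines}.
\item The conjecture is stated in \cite{FFL} without analyticity. We use this assumption in an essential way in \S\ref{sec: rigidity2}.
\end{itemize}

\paragraph{Conventions.}
We fix $0<a\le b$ such that the sectional curvatures of $M$ lie in $[-b^2,-a^2]$. The sectional curvature of orthonormal vectors $v,w$ is $\langle R(w,v)v,w\rangle$. Geodesics have unit speed. The letter $C$ denotes positive constants that do not depend on the points, vectors or sections being considered.

\section{Jacobi sections}\label{sec: jacobi}
In this section and the next two, $S$ is a geodesic $k$-submanifold of codimension $r=d-k\ge1$. Let $P$ be its universal cover, $\partial P$ the sphere at infinity, and $\Gamma=\pi_1(S)$. Let $\nu$ be the pullback to $P$ of the normal bundle, with its normal connection $\nabla$.

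\paragraph{The Jacobi equation.}
Since $S$ is totally geodesic, $B_vw=-R(w,v)v$ defines a symmetric endomorphism of $\nu_x$ for each $v\in T_xP$, and $B_v\ge a^2|v|^2$. A \emph{Jacobi section} is a smooth section $s$ of $\nu$ such that
\[
\nabla^2_{v,v}s=B_vs\qquad\text{for all }v\in TP.
\]
Equivalently, $s$ restricts to a Jacobi field on every geodesic of $P$. Polarization and the Ricci identity give
\begin{equation}\label{equ: prolong}
\nabla^2_{v,e}s=\tfrac12(B_{v+e}-B_v-B_e)s+\tfrac12R(v,e)s .
\end{equation}
Thus the jet $js=(s,\nabla s)$ satisfies a linear ordinary differential equation with bounded coefficients along each geodesic. We note two consequences.
\begin{enumerate}[label=(J\arabic*),itemsep=0mm]
\item A Jacobi section is analytic, and $|js(y)|\le e^{C\dist(x,y)}|js(x)|$ for all $x,y\in P$. In particular it is determined by its jet at one point.
\item If $s$ vanishes along a geodesic, then $\nabla s$ is parallel along that geodesic.
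\end{enumerate}

The group $\Gamma$ acts on the finite-dimensional space of Jacobi sections. A \emph{Jacobi space} is a nonzero subspace $E$ invariant under a finite index subgroup. We will freely replace $S$ by a finite cover, so that $E$ is invariant under $\Gamma$ itself. For a complete geodesic $c$ through $x$ with tangent vector $v$, set
\[
E^0_c=\{s\in E: s\text{ vanishes along }c\}=\{s\in E: s(x)=0,\ \nabla_vs=0\}.
\]
We call $E$ a \emph{Clifford space} if $E^0_c=0$ for every $c$. The submanifold $S$ has \emph{Clifford type} if it admits a Clifford space.

\paragraph{The splitting.}
Fix a Jacobi space $E$. For $\xi\in\partial P$, let $E^b(\xi)$ consist of those $s\in E$ for which $js$ is bounded along a ray to $\xi$. Let $E^s(\xi)$ consist of those for which $js$ tends to zero along such a ray. By (J1), the choice of the ray is irrelevant.

Along any geodesic we have $|s|''\ge a^2|s|$ wherever $s\ne0$. So if $s$ is bounded along a ray $c$ to $\xi$, then
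\begin{equation}\label{equ: stable}
|s(c(t))|\le e^{-at}|s(c(0))|\qquad(t\ge0).
\end{equation}
In that case \eqref{equ: prolong} shows that $\nabla s$ converges in a parallel frame along $c$, with error at most $Ce^{-at}|s(c(0))|$. Hence $s\in E^b(\xi)$ if and only if \eqref{equ: stable} holds, and $s\in E^s(\xi)$ if and only if
\begin{equation}\label{equ: strong}
|js(c(t))|\le Ce^{-at}|js(c(0))|\qquad(t\ge0).
\end{equation}
Both conditions are closed in $(\xi,s)$. In particular, the dimensions of $E^b(\xi)$ and $E^s(\xi)$ are upper semicontinuous in $\xi$.

\begin{Prop}\label{prop: splitting}
Let $E$ be a $\Gamma$-invariant Jacobi space.
\begin{enumerate}[label=\normalfont(\arabic*),itemsep=0mm]
\item The spaces $E^s(\xi)$ all have the same dimension $p$ and depend continuously on $\xi$. For every geodesic $c$ from $\eta$ to $\xi$,
\[
E=E^s(\xi)\oplus E^0_c\oplus E^s(\eta).
\]
In particular, $\dim E^0_c=\dim E-2p$ does not depend on $c$.
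\item If $c$ is the axis of $\gamma\in\Gamma\setminus\{1\}$, then $E^0_c$ is the sum of the generalized eigenspaces of $\gamma$ for the eigenvalues of modulus one.
\item A nonzero element of $E^s(\xi)$ vanishes nowhere. In particular, $p\le r$.
\end{enumerate}
\end{Prop}

\begin{proof}
A Jacobi field that does not vanish identically along $c$ grows exponentially in at least one direction. Therefore $E^b(\xi)\cap E^b(\eta)=E^0_c$, and (J2) gives
\begin{equation}\label{equ: transverse}
E^s(\xi)\cap E^b(\eta)=0\qquad\text{whenever }\xi\neq\eta.
\end{equation}
It follows that the sum in (1) is direct.

Suppose that $\gamma$ translates $c$ by $\ell>0$ towards $\xi$. Write $E=E_>\oplus E_1\oplus E_<$, according to whether the eigenvalues of $\gamma$ have modulus greater than, equal to, or less than one. Since $|js(c(t+n\ell))|=|j(\gamma^{-n}s)(c(t))|$, we have $E_>\subseteq E^s(\xi)$ and $E_<\subseteq E^s(\eta)$. Sections in $E_1$ grow at most polynomially along $c$, so $E_1\subseteq E^0_c$. As the sum is direct, all three inclusions are equalities. This proves (2), and shows that
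\[
\dim E^s(\xi)+\dim E^b(\eta)\ge\dim E
\]
when $\eta,\xi$ are the endpoints of an axis.

Closed geodesics are dense in the unit tangent bundle of $S$. By semicontinuity, the inequality holds for all $\xi\ne\eta$, and by \eqref{equ: transverse} it is an equality. Since $\partial P$ has more than two points, $\dim E^s(\xi)$ is a constant $p$, and $\dim E^b(\xi)=\dim E-p$. Continuity follows because \eqref{equ: strong} is a closed condition. Finally, $E^0_c=E^b(\xi)\cap E^b(\eta)$ has dimension at least $\dim E-2p$, which completes the proof of (1).

For (3), suppose that $s\in E^s(\xi)$ vanishes at $x$. By \eqref{equ: stable} it vanishes along the ray from $x$ to $\xi$. By (J2), $|\nabla s|$ is constant along this ray, hence zero. So $s=0$.
\end{proof}

\paragraph{The Wronskian.}
Given Jacobi sections $s$ and $s'$, define a vector field $\W(s,s')$ on $P$ by
\[
\langle\W(s,s'),v\rangle=\langle\nabla_vs,s'\rangle-\langle s,\nabla_vs'\rangle .
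\]
The bilinear map $\W$ is $\Gamma$-equivariant.

\begin{Lemma}\label{lem: wronskian}
Each $\W(s,s')$ is a Killing field. If a Jacobi space $E$ is not a Clifford space, then $\W$ is not identically zero on $E\times E$.
\end{Lemma}

\begin{proof}
For every $v$ we have $\langle\nabla_v\W(s,s'),v\rangle=\langle B_vs,s'\rangle-\langle s,B_vs'\rangle=0$, which is the Killing equation.

Choose a point $x$ where the evaluation map $E\to\nu_x$ has maximal rank. Near $x$, the values of the sections in $E$ form a subbundle $\nu'$ of $\nu$. If $E$ is not a Clifford space, Proposition~\ref{prop: splitting}(1) provides a nonzero $s\in E$ with $s(x)=0$. By (J1), $\nabla_es\neq0$ for some $e\in T_xP$. As $s$ is a section of $\nu'$ that vanishes at $x$, the vector $\nabla_es$ lies in $\nu'_x$. So $\nabla_es=s'(x)$ for some $s'\in E$, and $\langle\W(s,s'),e\rangle=|\nabla_es|^2\ne0$.
\end{proof}

\section{Submanifolds of Clifford type}\label{sec: clifford}
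We now show that Clifford type is a strong restriction. We use the theorem of Adams, Lax and Phillips \cite{ALP} on linear spaces of real matrices whose nonzero elements are all invertible. Such a space has dimension at most $\rho(n)$ if it consists of $n\times n$ matrices, and at most $\rho(p)+1$ if it consists of symmetric $2p\times2p$ matrices. From the definition, $\rho(p)\le2\log_2p+2$ and $\rho(p)\le p$, and the latter is an equality only for $p=1,2,4,8$.

\begin{Prop}\label{prop: clifford}
Suppose that $S$ has Clifford type. Then:
\begin{enumerate}[label=\normalfont(\arabic*),itemsep=0mm]
\item $k\le\rho(p)+1$ for some $1\le p\le d-k$, and hence $k\le2\log_2(d-k)+3$;
\item either $2k<d$, or $(d,k)$ is one of $(4,2)$, $(8,4)$, $(16,8)$;
\item $b\ge2a$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $E$ be a Clifford space. By Proposition~\ref{prop: splitting}, $\dim E=2p$ with $1\le p\le r$, and $E=E^s(\xi)\oplus E^s(\eta)$ for all $\xi\ne\eta$. Fix $x\in P$. For a unit vector $v\in T_xP$, let $c_v$ be its geodesic and $v^\pm\in\partial P$ the endpoints.

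(1) Consider the quadratic forms $q_v(s)=\langle\nabla_vs,s(x)\rangle$ on $E$. They depend linearly on $v\in T_xP$. Let $v$ be a unit vector. By \eqref{equ: stable} and Proposition~\ref{prop: splitting}(3), the form $q_v$ is negative definite on $E^s(v^+)$ and positive definite on $E^s(v^-)$. These subspaces are complementary, so $q_v$ is nondegenerate. We obtain a $k$-dimensional space of symmetric $2p\times2p$ matrices whose nonzero elements are invertible. Thus $k\le\rho(p)+1$.

(2) Suppose that $r\le k$. By (1), we have $k-1\le p\le r\le k$.

If $p=k-1$, the unit spheres of the spaces $E^s(\xi)$, for any fixed norm on $E$, form a bundle over $\partial P\cong\mathbf S^{k-1}$. Its total space is a closed manifold of dimension $2p-1$, which injects continuously into the unit sphere of $E$. By invariance of domain, every element of $E$ lies in some $E^s(\xi)$. Proposition~\ref{prop: splitting}(3) now shows that $E\to\nu_x$ is injective. So $2k-2\le r\le k$, and $(d,k)=(4,2)$.

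If $p=k$, then $r=k$, and there is a $k$-dimensional space of sections in $E$ that vanish at $x$. For each nonzero such section, $\nabla s:T_xP\to\nu_x$ is injective, because $E$ is a Clifford space. Hence $k\le\rho(k)$, and $k\in\{2,4,8\}$.

(3) The splitting $E=E^s(v^+)\oplus E^s(v^-)$ is continuous and $\Gamma$-equivariant in $v$. Its projections are therefore uniformly bounded for the norm $|js|$ taken at the base point of $v$.

Let $v,w\in T_xP$ be unit vectors at angle $\theta\in(0,1)$, and put $T=b^{-1}\log(1/\theta)$. By comparison, $\dist(c_v(T),c_w(T))\le\theta\sinh(bT)/b\le1/b$. Take $s\in E^s(v^+)$ with $|js(x)|=1$. By \eqref{equ: strong} and (J1), we have $|js(c_w(T))|\le Ce^{-aT}$. Write $s=s_++s_-$ with $s_\pm\in E^s(w^\pm)$. Then $|js_-(c_w(T))|\le Ce^{-aT}$ as well. Applying \eqref{equ: strong} to $s_-$, backwards along $c_w$, we get
\[
|js_-(x)|\le Ce^{-2aT}=C\theta^{2a/b}.
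\]
So $v\mapsto E^s(v^+)$ is H\"older of exponent $2a/b$ on the connected sphere $\mathbf S^{k-1}$. If $b<2a$, this map is constant, contradicting $E^s(v^+)\cap E^s(v^-)=0$.
\end{proof}

\begin{Ex}\label{eg: lines}
Let $M$ be a quotient of a hyperbolic space of dimension at least two over $\mathbb K=\mathbb C$, $\mathbb H$ or $\mathbb O$, and suppose that $S$ is covered by a $\mathbb K$-line. The normal components of the Killing fields of the ambient symmetric space form a Jacobi space. A $\mathbb K$-line is a smooth function of any one of its unit tangent vectors, so this is a Clifford space. Here $b=2a$, and the three hyperbolic planes give the three pairs $(d,k)$ in Proposition~\ref{prop: clifford}(2).
\end{Ex}

\section{Rigidity I: a single geodesic submanifold}\label{sec: rigidity1}
When $S$ does not have Clifford type, its Jacobi spaces look like those of a geodesic submanifold of a locally symmetric space.

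\begin{Thm}\label{thm: linear}
Suppose that $S$ does not have Clifford type, and let $E$ be a Jacobi space. Then $P$ is a symmetric space. Moreover, there is a parallel subbundle $\nu^E\subseteq\nu$, preserved by every $B_v$, such that for every unit vector $v\in T_xP$:
\begin{enumerate}[label=\normalfont(\arabic*),itemsep=0mm]
\item $\{(s(x),\nabla_vs):s\in E\}=\nu^E_x\oplus\nu^E_x$;
\item $(\nabla_vR)(w,v)v=0$ for all $w\in T_xP\oplus\nu^E_x$.
\end{enumerate}
\end{Thm}

In Steps 1--4 we assume that $E$ is \emph{irreducible}, meaning that it contains no smaller Jacobi space. This property persists when $\Gamma$ is replaced by a finite index subgroup. The general case is treated in Step 5.

\paragraph{Step 1: Find a Killing field.}
By Lemma~\ref{lem: wronskian}, $P$ has a nonzero Killing field, so its isometry group is not discrete. A theorem of Eberlein \cite{Eberlein} states that the universal cover of a closed negatively curved manifold is symmetric if its isometry group is not discrete. Hence $P$ is a symmetric space of rank one.

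Rescale the metric of $M$ so that the largest sectional curvature of $P$ is $-1$. The Jacobi operators of $P$ then have nonzero eigenvalues in $\{-1,-4\}$. Let $\h$ be the Lie algebra of the isometry group of $P$. It is simple, and we identify it with the space of Killing fields. For a unit vector $v$, let $X_v\in\h$ generate the transvections along the geodesic of $v$. For $\gamma\in\Gamma\setminus\{1\}$, let $\ell(\gamma)$ be the translation length.

\paragraph{Step 2: Locate the eigenvalues.}
\begin{Claim}\label{claim: integers}
Let $\gamma\in\Gamma\setminus\{1\}$. Every eigenvalue of $\gamma$ on $E$ has modulus $e^{n\ell(\gamma)}$ for some integer $n$ with $|n|\le C$.
\end{Claim}

\begin{proof}
Let $\mathcal O$ be the space of oriented geodesics of $P$, which is a connected analytic manifold. The space $E^0_c$ is the kernel of $s\mapsto(s(x),\nabla_vs)$, and its dimension is constant and positive. So the spaces $E^0_c$ form an analytic vector bundle $\mathcal E\to\mathcal O$. Their span is $\Gamma$-invariant, and hence equals $E$. It follows that each nonzero $u\in E^*$ restricts to an analytic section of $\mathcal E^*$ that is not identically zero.

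Let $c$ be the axis of $\gamma$, and let $F_i\subseteq E^*$ consist of the functionals whose section vanishes to order at least $i$ at $c$. The $F_i$ form a $\gamma$-invariant filtration. By analyticity their intersection is zero, so $F_i=0$ for large $i$. The leading Taylor coefficient gives a $\gamma$-equivariant injection
\[
F_i/F_{i+1}\longrightarrow\Sym^i(T_c^*\mathcal O)\otimes(E^0_c)^* .
\]
The eigenvalues of $\gamma$ on $E^0_c$ have modulus one, by Proposition~\ref{prop: splitting}(2). The space $T_c\mathcal O$ consists of the Jacobi fields of $P$ perpendicular to $c$, so there the moduli are among $e^{\pm\ell(\gamma)}$ and $e^{\pm2\ell(\gamma)}$. Hence all moduli on $E$ lie in $e^{\mathbb Z\ell(\gamma)}$. The bound on $n$ follows from (J1).
\end{proof}

\paragraph{Step 3: Extend the representation.}
We will use the following theorem of Benoist \cite{Benoist}. If a subgroup of a connected real linear semisimple group is Zariski dense, then the smallest closed cone containing the Jordan projections of its elements has nonempty interior in the Cartan subspace. Recall that in any linear representation, the logarithms of the moduli of the eigenvalues of an element are the values of the restricted weights on its Jordan projection.

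\begin{Claim}\label{claim: extend}
There is a representation of $\h$ on $E$ with the following property. For every unit vector $v$ with geodesic $c$, the operator $X_v$ has integer eigenvalues and $\ker X_v=E^0_c$.
\end{Claim}

\begin{proof}
Let $G$ be the Zariski closure of the image of $\Gamma$ in $\Aut(\h)\times\GL(E)$. After passing to a finite index subgroup, we may assume that this image lies in the identity component $G^\circ$ of the Lie group $G$. By the Borel density theorem, the Lie algebra of $G$ surjects onto $\h$. The representation $\h\oplus E$ of $G$ is faithful and completely reducible, so $G$ is reductive. Its Lie algebra is therefore a direct sum of ideals
\[
\h\oplus\mathfrak l\oplus\mathfrak z,
\]
where $\mathfrak l$ is semisimple, $\mathfrak z$ is the center, and $\mathfrak l\oplus\mathfrak z$ is the kernel of the projection to $\h$. The first summand gives a representation of $\h$ on $E$. Let $H$, $L$ and $Z$ be the connected subgroups corresponding to the three summands. They commute with one another, and their product is $G^\circ$.

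We first show that $L$ is compact. If it is not, $\mathfrak l$ has a nonzero Cartan subspace $\mathfrak a$. Fix one of the elements $X=X_v$. Since $\mathfrak l$ acts faithfully on $E$, there is a weight $(\mu,\chi)$ of $\mathbb RX\oplus\mathfrak a$ on $E$ with $\chi\in\mathfrak a^*$ nonzero; here $\mu\in\mathbb R$ is the value on $X$. The commutator subgroup $[\Gamma,\Gamma]$ is Zariski dense in $HL$. A nontrivial element $\gamma$ of it has Jordan projection of the form $(\ell(\gamma)X,Y_\gamma)$ with $Y_\gamma\in\mathfrak a$. By Claim~\ref{claim: integers},
\[
\mu\,\ell(\gamma)+\chi(Y_\gamma)=n\,\ell(\gamma)\qquad\text{for some integer }n\text{ with }|n|\le C.
\]
So all these Jordan projections lie in a finite union of hyperplanes, contradicting Benoist's theorem.

Next, Schur's lemma shows that $Z$ acts on $E$ by real or complex scalars. The map $\W:E\times E\to\h$ is $\Gamma$-equivariant, hence $G$-equivariant. In particular, $\W(zs,zs')=\W(s,s')$ for all $z\in Z$. Since $\W\ne0$, the scalars have modulus one.

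Now let $\gamma\in\Gamma\setminus\{1\}$ have axis $c$, with tangent vector $v$. Write $\gamma=hlz$ with $h\in H$, $l\in L$ and $z\in Z$. Then $h$ and $\gamma$ induce the same automorphism of $\h$. As $H$ has finite center, $h=e^{\ell(\gamma)X_v}h_0$, where $h_0$ centralizes $X_v$ and lies in a compact subgroup. Thus $\gamma$ acts on $E$ as the product of $e^{\ell(\gamma)X_v}$ and a commuting operator with bounded positive and negative powers.

The operator $X_v$ is diagonalizable over $\mathbb R$. On its $\mu$-eigenspace, the eigenvalues of $\gamma$ have modulus $e^{\mu\ell(\gamma)}$. Claim~\ref{claim: integers} gives $\mu\in\mathbb Z$, and Proposition~\ref{prop: splitting}(2) gives $\ker X_v=E^0_c$. All the $X_v$ are conjugate under $H$. So they all have integer eigenvalues, and $\ker X_v$ is continuous in $v$. Since $E^0_c$ is also continuous and axes are dense, the equality holds for every $v$.
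\end{proof}

\paragraph{Step 4: Solve the Jacobi equation.}
Fix a unit vector $v\in T_xP$ with geodesic $c$, and put $X=X_v$.

\begin{Claim}\label{claim: parity}
There is a decomposition $E=E^+\oplus E^-$ such that $XE^+=E^-$ and $XE^-\subseteq E^+$, and such that every section in $e^{tX}E^+$ vanishes at $c(t)$, for all $t\in\mathbb R$.
\end{Claim}

\begin{proof}
Choose a unit vector $e\perp v$ so that $v$ and $e$ are tangent to a totally geodesic plane of curvature $-1$ in $P$. Then $X$ and $X_e$ generate a copy of $\mathfrak{sl}_2(\mathbb R)$ in which $\operatorname{ad}X$ has eigenvalues $0,\pm1$. The eigenvalues of $X$ on $E$ are integers. So as a module over this subalgebra, $E$ is a sum of spaces $V$ of binary forms of even degree $2n$.

In the complexification of $V$, use variables $z,w$ that diagonalize the rotation group of the plane about $x$ and in which $X=\frac12(z\partial_w+w\partial_z)$. Let $V^+$ and $V^-$ be spanned by the monomials of even and of odd degree in $z$, respectively. These are the two eigenspaces of the rotation by $\pi$, so they are defined over $\mathbb R$. Their dimensions are $n+1$ and $n$. The operator $X$ interchanges them, and its kernel is spanned by $(z^2-w^2)^n\in V^+$. Hence $XV^+=V^-$.

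Every monomial of $V^+$ occurs in $(z^2-w^2)^n$, and distinct monomials have distinct rotation weights. So the rotates of $\ker X$ span $V^+$. Summing over all $V$, we obtain a decomposition $E=E^+\oplus E^-$ in which $E^+$ is spanned by the spaces $\ker X_u$, as $u$ ranges over the unit vectors in the span of $v$ and $e$.

Finally, $e^{tX}\ker X_u=\ker(\Ad(e^{tX})X_u)$, and $\Ad(e^{tX})X_u$ generates the transvections along a geodesic through $c(t)$. By Claim~\ref{claim: extend}, the sections in this kernel vanish at $c(t)$.
\end{proof}

\begin{Claim}\label{claim: irreducible}
Theorem~\ref{thm: linear} holds for irreducible $E$, with $\nu^E_x=\{s(x):s\in E\}$.
\end{Claim}

\begin{proof}
Trivialize $\nu$ along $c$ by parallel transport, and write $B(t)=B_{c'(t)}$. Define linear maps
\[
F(t):E^-\to\nu_{c(t)},\qquad F(t)y=(e^{tX}y)(c(t)).
\]
Given $s\in E$, let $y(t)$ be the component of $e^{-tX}s$ in $E^-$. By Claim~\ref{claim: parity},
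\[
s(c(t))=F(t)y(t)\qquad\text{and}\qquad y''=X^2y .
\]
Since $XE^+=E^-$, for each fixed $t$ the pair $(y(t),y'(t))$ takes every value in $E^-\oplus E^-$ as $s$ ranges over $E$. The Jacobi equation for $s$ reads
\[
F''y+2F'y'+FX^2y=BFy .
\]
As $y$ and $y'$ are arbitrary, we conclude that
\[
F'=0\qquad\text{and}\qquad B(t)F=FX^2 .
\]

The image of $F(t)$ is $\nu^E_{c(t)}$. So these spaces are parallel along $c$ and preserved by $B(t)$, and the restriction of $B(t)$ to them is constant. Since $c$ was arbitrary, $\nu^E$ is a parallel subbundle, and (2) holds for $w\in\nu^E_x$. For $w\in T_xP$, it holds because $P$ is symmetric and totally geodesic. Statement (1) follows from $(s(x),\nabla_vs)=(Fy(0),Fy'(0))$.
\end{proof}

\paragraph{Step 5: Remove the irreducibility assumption.}
\begin{proof}[Proof of Theorem~\ref{thm: linear}]
We use induction on $\dim E$. Choose an irreducible Jacobi space $E_1\subseteq E$, and let $\nu_1$ be its subbundle from Claim~\ref{claim: irreducible}. The orthogonal complement $\nu_1^\perp$ is parallel and preserved by the symmetric operators $B_v$. So orthogonal projection to $\nu_1^\perp$ takes Jacobi sections to Jacobi sections. It kills $E_1$, and it commutes with a finite index subgroup of $\Gamma$. The image $E_2$ of $E$ is therefore zero or a Jacobi space of smaller dimension.

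Let $\nu_2\subseteq\nu_1^\perp$ be the subbundle associated with $E_2$ by induction, with $\nu_2=0$ if $E_2=0$. Set $\nu^E=\nu_1\oplus\nu_2$. Statement (2) is clear. The set in (1) is a subspace of $\nu^E_x\oplus\nu^E_x$ that contains $\nu_{1,x}\oplus\nu_{1,x}$ and projects onto $\nu_{2,x}\oplus\nu_{2,x}$. So it is the whole space.
\end{proof}

\section{Rigidity II: families of geodesic submanifolds}\label{sec: rigidity2}
We now pass from Jacobi sections to actual families. All subanalytic sets below are subanalytic subsets of compact analytic manifolds. We use the following standard facts; see \cite{BM,vdDM}, as well as \cite{Tamm} for (S2) and \cite{KR} for (S4).
\begin{enumerate}[label=(S\arabic*),itemsep=0mm]
\item The class of subanalytic sets is closed under Boolean operations, products and projections. A subanalytic set has finitely many connected components, and they are subanalytic.
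\item If $A$ is a nonempty subanalytic set, let $A^{\mathrm{reg}}$ be the set of points near which $A$ is an analytic submanifold of dimension $\dim A$. Then $A^{\mathrm{reg}}$ is subanalytic, and $\dim(A\setminus A^{\mathrm{reg}})<\dim A$.
\item If a submanifold $A$ is subanalytic, then so is the graph of its Gauss map $x\mapsto T_xA$.
\item A subanalytic set of dimension $m$ has finite $m$-dimensional volume.
\end{enumerate}

\paragraph{Step 1: Parametrize the totally geodesic submanifolds.}
Let $\pi:\Gr_k(M)\to M$ be the bundle of tangent $k$-planes. For a plane $W\subseteq T_xM$, the map $\exp_x|_W$ is an analytic immersion. Let $\mathcal Z\subseteq\Gr_k(M)$ be the set of $W$ for which this immersion is totally geodesic. By analyticity, it is enough that the second fundamental form vanish on the unit ball of $W$. So $\mathcal Z$ is subanalytic.

For $W\in\mathcal Z$, the tangent planes of $\exp_x|_W$ form an injectively immersed submanifold of $\Gr_k(M)$, which we call the \emph{leaf} through $W$. The leaves partition $\mathcal Z$, and the compact leaves are the geodesic $k$-submanifolds. Each leaf is an integral manifold of the analytic distribution $\mathcal D$ whose value at $W$ is the horizontal lift of $W$. A subset of $\mathcal Z$ is \emph{saturated} if it is a union of leaves.

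The local flows of analytic vector fields tangent to $\mathcal D$ preserve each leaf, and any two points of a leaf are joined by a chain of their orbits. Consequently, if $A$ is saturated and subanalytic, then so are $A\setminus A^{\mathrm{reg}}$ and each component of $A^{\mathrm{reg}}$.

\paragraph{Step 2: Differentiate a family.}
In Steps 2--4, $A\subseteq\mathcal Z$ is a connected analytic submanifold of dimension greater than $k$ that is saturated and subanalytic. Set
\[
\widehat A=\{(W,v):W\in A,\ v\in W,\ |v|=1\},
\]
and let $\widehat\pi:\widehat A\to T_1(M)$ be the map $(W,v)\mapsto v$. The geodesic flows of the leaves define a flow on $\widehat A$, which $\widehat\pi$ intertwines with the geodesic flow of $M$. For $W\in A$, write $T(W)=d\pi(T_WA)$. This subspace contains $W$.

\begin{Claim}\label{claim: tangent}
Let $S\subseteq A$ be a compact leaf that does not have Clifford type. Then $\dim T(W)$ is a constant $m_S>k$ for $W\in S$, and $\widehat\pi$ has rank $2m_S-1$ at every point over $S$. Moreover, every $W\in S$ satisfies
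\begin{equation}\label{equ: symmetric}
(\nabla_vR)(w,v)v=0\qquad\text{for all }v\in W\text{ and }w\in T(W).
\end{equation}
\end{Claim}

\begin{proof}
The leaves foliate $A$, so $TA/\mathcal D$ carries a flat connection along $S$, given by linearized holonomy. Its parallel sections over the universal cover $P$ form a space of dimension $\dim A-k>0$, on which $\pi_1(S)$ acts.

Locally, each parallel section is the derivative of a one-parameter family of leaves. Let $s$ be the normal component of the corresponding variation of $P$ in $M$. Every geodesic of $P$ can be varied through geodesics of these leaves, and the normal component of the resulting Jacobi field is $s$. So $s$ is a Jacobi section. The horizontal and vertical splitting identifies $T\Gr_k(M)/\mathcal D$ along $P$ with $\nu\oplus\Hom(TP,\nu)$, and it identifies the parallel section with $(s,\nabla s)$. The sections $s$ therefore form a Jacobi space $E$.

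At a point $W$ over $x$, we have $T(W)=W\oplus\{s(x):s\in E\}$. The image of $d\widehat\pi$ at $(W,v)$ is the direct sum of the tangent space to $T_1(S)$ and the space $\{(s(x),\nabla_vs):s\in E\}$. The claim now follows from Theorem~\ref{thm: linear}, with $m_S=k+\operatorname{rank}\nu^E$.
\end{proof}

\paragraph{Step 3: Integrate.}
Let $m$ be the maximum of $\dim T(W)$ over $A$. In this step and the next we make two assumptions:
\begin{enumerate}[label=(\roman*),itemsep=0mm]
\item the identity \eqref{equ: symmetric} holds for every $W\in A$;
\item $A$ contains a compact leaf $S$ that does not have Clifford type and has $m_S=m$.
\end{enumerate}

\begin{Claim}\label{claim: integrate}
There is a complete, locally symmetric, totally geodesic immersed submanifold $Q$ of dimension $m>k$ such that $\pi|_A$ factors through an analytic map $A\to Q$.
\end{Claim}

\begin{proof}
Take $W_0\in S$. Near $W_0$, the map $\pi|_A$ has constant rank $m$. So it maps a connected neighborhood $U$ of $W_0$ onto a connected analytic $m$-submanifold $Q_0$ of $M$, whose tangent space at $\pi(W)$ is $T(W)$. The map $\widehat\pi$ sends the part of $\widehat A$ over $U$ into $T_1(Q_0)$. By Claim~\ref{claim: tangent} it is a submersion at the points over $W_0$, so its image contains a nonempty open subset of $T_1(Q_0)$.

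Let $v$ be a vector in this image. The geodesic of $M$ tangent to $v$ runs in a leaf of $A$, and hence stays in $Q_0$ for a short time. So the second fundamental form of $Q_0$ vanishes on $(v,v)$. By (i), we also have $(\nabla_vR)(w,v)v=0$ for all $w$ tangent to $Q_0$. By analyticity, both identities hold on all of $T_1(Q_0)$. The first says that $Q_0$ is totally geodesic. The second says that the Jacobi equation of $Q_0$ has constant coefficients along every geodesic. The geodesic symmetries of $Q_0$ are then local isometries, so $Q_0$ is locally symmetric.

Lift a small piece of $Q_0$ around $\pi(W_0)$ to the universal cover $\widetilde M$, and let $\widetilde Q$ be the exponential image of its tangent space at the lift of $\pi(W_0)$. This is a closed analytic submanifold of $\widetilde M$ containing the lifted piece. By analytic continuation it is totally geodesic and locally symmetric. It is thus a symmetric space of rank one.

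Let $\widetilde A$ be the component of the preimage of $A$ in $\Gr_k(\widetilde M)$ that contains the corresponding lift of $W_0$. An open subset of $\widetilde A$ projects into $\widetilde Q$, so all of $\widetilde A$ does. The projection of $\widetilde A$ contains an open subset of $\widetilde Q$. Hence the stabilizer of $\widetilde A$ in $\pi_1(M)$ is contained in the stabilizer $\Delta$ of $\widetilde Q$. We take $Q=\Delta\backslash\widetilde Q$.
\end{proof}

\paragraph{Step 4: Prove compactness.}
\begin{Claim}\label{claim: compact}
The manifold $Q$ is compact.
\end{Claim}

\begin{proof}
Taking tangent planes identifies $Q$ isometrically with a leaf in $\Gr_m(M)$. Consider the set
\[
Q'=\{T(W):W\in A,\ \dim T(W)=m\}\subseteq\Gr_m(M).
\]
It is an open subset of this leaf, and it is subanalytic by (S1) and (S3). So it has dimension $m$, and by (S4) it has finite volume.

The map $A\to Q$ induces a map $\widehat A\to T_1(Q)$ that intertwines the geodesic flows. The set where the latter map is a submersion is open and flow invariant, and it is nonempty by (ii). Its image $\Omega$ is a nonempty open subset of $T_1(Q)$, invariant under the geodesic flow. The base points of the vectors in $\Omega$ lie in $Q'$. Thus $\Omega$ has finite positive volume.

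Let $G_Q$ be the identity component of the isometry group of $\widetilde Q$, and let $\Delta'$ be the finite index subgroup of $\Delta$ acting by elements of $G_Q$. The indicator function of $\Omega$ lifts to a nonzero function in $L^2(\Delta'\backslash G_Q)$ that is invariant under a noncompact one-parameter subgroup. By the Howe--Moore theorem \cite{HM}, a vector in a unitary representation of a connected simple Lie group with finite center that is fixed by a noncompact closed subgroup is fixed by the whole group. So our function is constant, and $Q$ has finite volume.

A geodesic loop in $Q$ is also a geodesic loop in $M$. The injectivity radius of $Q$ is therefore bounded below, and $Q$ is compact.
\end{proof}

\paragraph{Step 5: Proofs of the main theorems.}
\begin{proof}[Proof of Theorem~\ref{thm: general}]
We may assume that $k<d$. Call a leaf \emph{good} if it is compact and does not have Clifford type. We prove the following statement for every saturated subanalytic set $A\subseteq\mathcal Z$: all but finitely many of the good leaves in $A$ lie in a finite collection of locally symmetric geodesic submanifolds of dimension greater than $k$. The theorem is the case $A=\mathcal Z$.

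We use induction on $\dim A$, the empty set being trivial. By (S1), (S2) and Step 1, we may assume that $A$ is a connected analytic submanifold. If $\dim A=k$, then $A$ is a single leaf and there is nothing to prove. Otherwise, let $m$ be the maximum of $\dim T(W)$ over $A$, and define two saturated subsets:
\begin{itemize}[itemsep=0mm]
\item $A_1$ is the union of the leaves of $A$ on which $\dim T(W)<m$ everywhere;
\item $A_2$ is the union of the leaves of $A$ on which \eqref{equ: symmetric} holds everywhere.
\end{itemize}
Each of the two conditions expresses the vanishing of an analytic tensor on $A$. It therefore holds on the whole leaf through $W$ as soon as it holds on the unit ball about $W$ in that leaf. This ball consists of the parallel translates of $W$ along the geodesics $\exp(tu)$, $0\le t\le1$, with $u\in W$ and $|u|\le1$. By (S1) and (S3), the sets $A_1$ and $A_2$ are subanalytic.

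The set $A_1$ has empty interior in $A$, so $\dim A_1<\dim A$. If every good leaf of $A$ lies in $A_1$, we are done by induction. By Claim~\ref{claim: tangent}, every good leaf of $A$ lies in $A_2$, so we are also done if $\dim A_2<\dim A$.

In the remaining case, some good leaf $S$ has $m_S=m$, and $A_2$ has an interior point. By analyticity, $A_2=A$. Thus assumptions (i) and (ii) hold. Claims~\ref{claim: integrate} and \ref{claim: compact} give a single locally symmetric geodesic $m$-submanifold, with $m>k$, that contains every leaf of $A$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm: main} and \ref{thm: pinched}]
In the setting of Theorem~\ref{thm: pinched}, infinitely many of the maximal geodesic submanifolds have the same dimension $k$, and by compactness we may take $a=1$ and $b<2$. So in either theorem, as well as under the condition of Remark~\ref{rmk: range}, Proposition~\ref{prop: clifford} shows that no geodesic $k$-submanifold has Clifford type.

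By Theorem~\ref{thm: general}, some maximal geodesic $k$-submanifold lies in a locally symmetric geodesic submanifold of larger dimension. By maximality, that submanifold has dimension $d$. Hence $M$ is locally symmetric. If $M$ is strictly quarter-pinched, it follows that $M$ has constant curvature.

A finite-volume real or complex hyperbolic manifold with infinitely many maximal geodesic submanifolds is arithmetic, by \cite{BFMS1} and \cite{BFMS2}. In the remaining rank one symmetric spaces, every lattice is arithmetic, by \cite{Corlette} and \cite{GS}. So $M$ is arithmetic.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BFMS23}

\bibitem[ALP65]{ALP} J.~F. Adams, P.~D. Lax and R.~S. Phillips. On matrices whose real linear combinations are nonsingular. \emph{Proc. Amer. Math. Soc.} 16 (1965), 318--322; correction, 17 (1966), 945--947.

\bibitem[BFMS21]{BFMS1} U.~Bader, D.~Fisher, N.~Miller and M.~Stover. Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.} 193 (2021), 837--861.

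\bibitem[BFMS23]{BFMS2} U.~Bader, D.~Fisher, N.~Miller and M.~Stover. Arithmeticity, superrigidity and totally geodesic submanifolds of $\mathrm{SU}(n,1)$. \emph{Invent. Math.} 233 (2023), 169--222.

\bibitem[BU23]{BU} G.~Baldi and E.~Ullmo. Special subvarieties of non-arithmetic ball quotients and Hodge theory. \emph{Ann. of Math.} 197 (2023), 159--220.

\bibitem[Ben97]{Benoist} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires. \emph{Geom. Funct. Anal.} 7 (1997), 1--47.

\bibitem[BM88]{BM} E.~Bierstone and P.~Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem[Cor92]{Corlette} K.~Corlette. Archimedean superrigidity and hyperbolic geometry. \emph{Ann. of Math.} 135 (1992), 165--182.

\bibitem[DM96]{vdDM} L.~van den Dries and C.~Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.} 84 (1996), 497--540.

\bibitem[Ebe82]{Eberlein} P.~Eberlein. Isometry groups of simply connected manifolds of nonpositive curvature II. \emph{Acta Math.} 149 (1982), 41--69.

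\bibitem[EFW18]{EFW} A.~Eskin, S.~Filip and A.~Wright. The algebraic hull of the Kontsevich--Zorich cocycle. \emph{Ann. of Math.} 188 (2018), 281--313.

\bibitem[Fer70]{Ferus} D.~Ferus. Totally geodesic foliations. \emph{Math. Ann.} 188 (1970), 313--316.

\bibitem[FFL24]{FFL} S.~Filip, D.~Fisher and B.~Lowe. Finiteness of totally geodesic hypersurfaces. arXiv:2408.03430.

\bibitem[GS92]{GS} M.~Gromov and R.~Schoen. Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one. \emph{Publ. Math. IH\'ES} 76 (1992), 165--246.

\bibitem[GT87]{GT} M.~Gromov and W.~Thurston. Pinching constants for hyperbolic manifolds. \emph{Invent. Math.} 89 (1987), 1--12.

\bibitem[Han26]{Hanson} N.~Hanson. Totally geodesic submanifolds in products of non-positively curved manifolds. arXiv:2604.01415.

\bibitem[HPW15]{HPW} C.~He, P.~Petersen and W.~Wylie. Warped product rigidity. \emph{Asian J. Math.} 19 (2015), 135--170.

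\bibitem[HM79]{HM} R.~Howe and C.~Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.} 32 (1979), 72--96.

\bibitem[KR89]{KR} K.~Kurdyka and G.~Raby. Densit\'e des ensembles sous-analytiques. \emph{Ann. Inst. Fourier} 39 (1989), 753--771.

\bibitem[MM22]{MM} G.~Margulis and A.~Mohammadi. Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces. \emph{Ergodic Theory Dynam. Systems} 42 (2022), 1188--1219.

\bibitem[MRT26]{MRT} J.~Marshall Reber and I.~Terek. Finiteness of totally magnetic hypersurfaces. arXiv:2602.00439.

\bibitem[MW19]{MW} T.~Murphy and F.~Wilhelm. Random manifolds have no totally geodesic submanifolds. \emph{Michigan Math. J.} 68 (2019), 323--335.

\bibitem[Tam81]{Tamm} M.~Tamm. Subanalytic sets in the calculus of variation. \emph{Acta Math.} 146 (1981), 167--199.

\bibitem[TZ25]{TZ} T.~Torkaman and Y.~Zhang. Effective equidistribution of intersection points in hyperbolic manifolds. arXiv:2512.01143.

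\bibitem[Zha26]{Zhang} D.~Zhang. Tomter's example revisited. arXiv:2608.11097.

\end{thebibliography}
\end{document}
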